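\documentclass[11pt,a4paper]{article}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\csp}{CSP}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\newcommand{\sA}{\mathbb A}
\newcommand{\sI}{\mathbb I}
\newcommand{\sP}{\mathbb P}
\newcommand{\sG}{\mathbb G}

\title{Constraint Satisfaction Problems over $\omega$-Categorical Structures of
Bounded Width: a Trichotomy between FO, L-complete and NL-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dorochko and Wrona recently showed that the Constraint Satisfaction Problem
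(CSP) of a first-order expansion of a finitely bounded homogeneous
model-complete core is first-order definable or L-hard. They proposed to
identify next the structures of bounded width whose CSPs are in L and in NL.

We solve this problem for L. We prove that the CSP of every $\omega$-categorical
structure of bounded width is first-order definable, L-complete, or NL-hard.
No homogeneity, finite boundedness or core assumption is needed. The main step
shows that, unless a simple pattern makes the problem NL-hard, obstructions of
bounded treewidth can be replaced by obstructions of bounded pathwidth. For
finite structures it follows that every CSP is in L, NL-hard, or
Mod$_p$L-hard for some prime $p$.
\end{abstract}

\noindent{\small\textit{Keywords:} constraint satisfaction problems,
$\omega$-categorical structures, bounded width, logarithmic space,
NL-hardness, dichotomies}

\section{Introduction}

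Complexity classifications are most useful when they cover many problems at
once. The Constraint Satisfaction Problem $\csp(\sA)$ is a convenient setting
for them. It asks whether a given finite structure has a homomorphism to a fixed
relational structure $\sA$. For finite $\sA$ this problem is in P or
NP-complete, as conjectured by Feder and Vardi~\cite{FV} and proved by
Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk}. The Bodirsky--Pinsker
conjecture~\cite{BPP} predicts the same for first-order reducts of finitely
bounded homogeneous structures, and it remains open.

There are finer boundaries inside P. Larose and Tesson~\cite{LT} proved that a
finite-domain CSP is first-order definable or L-hard. They also formulated
conjectures describing the CSPs in L and in NL. The conjecture on L was verified
for two-element structures~\cite{ABISV}, for structures with a Maltsev
polymorphism~\cite{DL}, and for list homomorphisms to digraphs~\cite{EHLR}.
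Kazda~\cite{Kaz} proved it for finite structures of bounded pathwidth duality.
The lowest of these boundaries has recently been carried over to infinite
structures.

\begin{theorem}[Dorochko--Wrona~\cite{DW}]
Let $\sA$ be a finite-signature first-order expansion of a finitely bounded
homogeneous model-complete core. Then $\csp(\sA)$ is first-order definable or
L-hard under first-order reduction.
\end{theorem}

As the next goal, \cite{DW} proposes to identify the finite and infinite
structures of \emph{bounded width}, i.e., those solvable by local consistency,
whose CSPs are in L and in NL. We do this for L.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\sA$ be an $\omega$-categorical structure with a finite relational
signature. If $\sA$ has bounded width, then one of the following holds.
\begin{itemize}
\item $\csp(\sA)$ is first-order definable.
\item $\csp(\sA)$ is in L, and it is L-hard under first-order reduction.
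\item $\csp(\sA)$ is NL-hard under logarithmic-space reduction.
\end{itemize}
\end{theorem}

The theorem covers every structure of bounded width within the
Bodirsky--Pinsker conjecture. Some assumption besides $\omega$-categoricity is to
be expected, since $\omega$-categorical CSPs in general can be coNP-intermediate
(unless P${}={}$NP) or undecidable, and they occur at every level of the
polynomial hierarchy~\cite{BG,GPR,BBHS}.

Finite structures count as $\omega$-categorical. The CSP of a finite structure
without bounded width is Mod$_p$L-hard for some prime $p$~\cite{BK,LT}. Hence we
also obtain the dichotomy predicted by the conjecture on L.

\begin{corollary}\label{cor:finite}
Let $\sA$ be a finite structure with a finite signature. Then $\csp(\sA)$ is in
L, NL-hard, or Mod$_p$L-hard for some prime $p$.
\end{corollary}

The next example shows the main difficulty.

\begin{example}\label{ex:pairs}
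Let $\sA$ have domain $\mathbb N^2$. Its relations are the diagonal $C$, the
complement of $C$, and
$R=\{((a,b),(b,c),(a,c)) \mid a,b,c\in\mathbb N\}$. Then $R(x,y,z)$, $C(x)$ and
$C(y)$ together imply $C(z)$, just as in a Horn clause. Take a complete binary
tree of $R$-constraints, with $C$ at the leaves and its complement at the root.
This is a minimal unsatisfiable instance, and its pathwidth grows with its
depth. Nevertheless $\csp(\sA)$ is in L. One can carry a single natural number
around the tree, from the first coordinate of the root through all the leaves to
the second coordinate of the root.
\end{example}

\subsection{Proof strategy}

\paragraph{Reversibility.}
We pass to the model-complete core and consider its primitive positive definable
binary relations $e$ with $e\circ e=e$. We call the core \emph{reversible} if
each such $e$ is an equivalence relation on the points that have both a
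predecessor and a successor. If this fails, then $e$ encodes digraph
reachability or digraph acyclicity, and the CSP is NL-hard. The second
possibility occurs in $(\mathbb Q;<)$ and in no finite structure.

\paragraph{Paths.}
In a reversible core, a long path of $e$-constraints can be checked by undirected
connectivity. Together with Simon's factorization theorem, this finds
obstructions of bounded pathwidth in logarithmic space.

\paragraph{Trees.}
It remains to turn trees into paths. We show that in a reversible core of bounded
width, every rule that can be iterated like a Horn clause behaves as in
Example~\ref{ex:pairs}. Its inputs have a left and a right ``coordinate'', and
the fact being derived says that the two are equal. Moreover, equalities between
coordinates imply further equalities only by transitivity. So the derivation can
be replaced by a tour through the leaves.

\paragraph{Related ideas in other papers.}
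Idempotent relations refine the balanced implications of~\cite{DW}, and
Proposition~\ref{prop:fo} adapts the argument of that paper.
Proposition~\ref{prop:log} is an $\omega$-categorical counterpart of Kazda's
theorem, with a different proof. The lemmata of Section~\ref{sect:algebra} are
modelled on commutator theory in $n$-permutable varieties~\cite{HM,KK}. We prove
them directly, because our polymorphisms need not be idempotent or generate
finite algebras. Lemma~\ref{lem:abelian} uses the observation of Feder and
Vardi~\cite{FV} that local consistency cannot count.

\subsection{Significance and the future work}

A first-order definable CSP has obstructions of bounded size. At the boundary of
L the obstructions are unbounded on both sides, and one has to control their
shape. Bounded pathwidth duality is a hypothesis in~\cite{Kaz}, and
in~\cite{BKW} it is derived from a near-unanimity polymorphism of a finite
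structure. Here it follows from the absence of the NL-hard pattern.

We do not settle the Bodirsky--Pinsker conjecture, nor the question
from~\cite{DW} about the boundary between NL and P-complete. We return to what is
left in Section~\ref{sect:future}.

\subsection{Organization of the paper}

Section~\ref{sect:prelim} fixes the terminology. Section~\ref{sect:hard} contains
the hardness results and Section~\ref{sect:paths} the algorithm.
Section~\ref{sect:algebra} studies reversible cores of bounded width.
Section~\ref{sect:trees} turns trees into paths and proves
Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sect:prelim}

See~\cite{Book} for background. All structures are at most countable and have a
finite relational signature.

\subsection{Structures and formulae}

A structure $\sA$ is \emph{$\omega$-categorical} if its automorphism group has
finitely many orbits on $A^m$ for every $m$. In this paper \emph{definable} means
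definable in $\sA$ by a primitive positive formula, with equality and without
parameters. An $\omega$-categorical structure has finitely many definable
relations of each arity. It has the same CSP as its \emph{model-complete core},
an $\omega$-categorical structure in which every orbit of tuples is
definable~\cite{Cores}. From now on $\sA$ is such a core.

A \emph{sort} is a quotient of a definable subset of some $A^m$ by a definable
equivalence relation. A relation on sorts is definable if its preimage is.
Products, definable subsets and definable quotients of sorts are again sorts. We
write $0_U$ for the equality relation on a sort $U$, and call the pairs in $0_U$
\emph{trivial}.

Binary relations are composed from left to right. We write
$C+E=\{b\mid (a,b)\in E\text{ for some }a\in C\}$. A relation $e$ is
\emph{idempotent} if $e\circ e=e$, and then we put $M(e)=\dom(e)\cap\ran(e)$.
Every definable binary relation on a sort has an idempotent power.

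\begin{definition}
The core $\sA$ is \emph{reversible} if, for every $m$, every definable idempotent
relation $e$ on $A^m$ restricts to an equivalence relation on $M(e)$.
\end{definition}

By taking preimages, the same property then holds on every sort. In particular,
in a reversible core every edge of a definable reflexive relation on a sort lies
on a directed cycle, since an idempotent power of that relation is symmetric.

\subsection{CSPs and bounded width}

An instance $\sI$ is \emph{satisfiable} if it has a homomorphism to $\sA$. An
\emph{obstruction} for $\sI$ is an unsatisfiable finite structure with a
homomorphism to $\sI$. We say that $\sA$ has \emph{bounded width} if for some $k$
every unsatisfiable instance has an obstruction with a tree decomposition whose
bags have at most $k$ elements. For $\omega$-categorical structures this is
equivalent to solvability by Datalog, and hence by local consistency~\cite{BD}.
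With path decompositions in place of tree decompositions we get \emph{bounded
pathwidth duality}~\cite{Dal}. Both properties depend only on the CSP.

A conjunction of atoms is \emph{$K$-consistent} if there is a non-empty family of
partial assignments with the following properties. The family is closed under
restriction, each member satisfies the atoms within its domain, and each member
defined on fewer than $K$ variables extends within the family to any further
variable. Solvability by Datalog is inherited through primitive positive
interpretations (see~\cite{ABD} and~\cite[Chapter~8]{Book}). This gives the
following.

\begin{fact}\label{fact:width}
Let $\sA$ have bounded width. For every sort and every finite set of definable
relations on it, there is $K$ such that every $K$-consistent conjunction of atoms
over these relations is satisfiable.
\end{fact}

We also use Simon's factorization theorem~\cite{Simon}.

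\begin{fact}\label{fact:simon}
For every finite semigroup there is $H$ such that every non-empty word over the
semigroup can be built from single letters in at most $H$ rounds. In each round
we may concatenate two words built earlier, or any number of words built earlier
whose products are all equal to the same idempotent.
\end{fact}

\subsection{Reductions}

First-order reductions are as in~\cite{LT,DW}. \emph{Graph Unreachability} asks
whether, in an undirected graph with sources and targets, no source is connected
to a target. It is in L by~\cite{Rei}, and it is the L-complete problem used for
L-hardness in~\cite{LT,DW}. \emph{Digraph Unreachability} and \emph{Digraph
Acyclicity} are NL-complete. Constraints over finitely many definable relations
can be replaced by their definitions in logarithmic space~\cite{LT}.

\section{Hardness results}\label{sect:hard}

\begin{proposition}\label{prop:nl}
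If $\sA$ is not reversible, then $\csp(\sA)$ is NL-hard.
\end{proposition}

\begin{proof}
Let $e$ be a definable idempotent relation that is not an equivalence relation on
$M(e)$. Call a point $c$ \emph{looped} if $(c,c)\in e$.

Let $a\in M(e)$. Using $e\subseteq e\circ e$ repeatedly, we find predecessors
$c_0,c_1,\ldots$ of $a$ with $(c_i,c_j)\in e$ for $i<j$. We may assume that they
lie in one orbit $O$. Suppose that the points of $O$ are not looped. Given a
digraph, impose $O(x_s)$ for each vertex $s$ and $e(x_s,x_t)$ for each arc
$(s,t)$. A cycle would give a looped point in $O$, whereas an acyclic digraph
maps into the chain $c_0,c_1,\ldots$. So Digraph Acyclicity reduces to
$\csp(\sA)$. The same argument applies to successors.

We may therefore assume that every $a\in M(e)$ has a looped predecessor and a
looped successor. If $e$ were symmetric on looped points, transitivity would make
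every such $a$ looped, and $e$ would be an equivalence relation on $M(e)$. Hence
there are looped $b,b'$ with $(b,b')\in e$ and $(b',b)\notin e$.

Given a digraph with vertices $s\ne t$, impose $e(x_u,x_v)$ for each arc $(u,v)$,
and require $(x_t,x_s)$ to lie in the orbit of $(b,b')$. A path from $s$ to $t$
forces $(b',b)\in e$, so there is no solution. If there is no such path, we
obtain a solution by assigning $b'$ to the vertices reachable from $s$ and $b$ to
the others.
\end{proof}

\begin{proposition}\label{prop:fo}
Let $\sA$ be reversible and of bounded width. Then $\csp(\sA)$ is first-order
definable or L-hard under first-order reduction.
\end{proposition}

\begin{proof}
Let $k$ witness bounded width. A \emph{block} is a finite structure $\sG$ with
two injective $k$-tuples $\mathbf u,\mathbf v$ such that $u_i\ne v_j$ for
$i\neq j$. Its \emph{type} is the pair $(P,E)$, where $P=\{i\mid u_i=v_i\}$ and
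$E=\{(g(\mathbf u),g(\mathbf v))\mid g\colon\sG\to\sA\}$. Gluing two blocks end
to end gives the type $(P\cap P',E\circ E')$, so the types form a finite
semigroup.

Suppose first that some block $\sG$ has an idempotent type $(P,e)$, and that some
$a,b\in M(e)$ agree on $P$ and satisfy $(a,b)\notin e$. We reduce from Graph
Unreachability. Take tuples of variables $\mathbf y,\mathbf y'$ and a definition
of the orbit of $(a,b)$ on them, eliminating its equalities by identifying
variables. For each vertex $s$ take a tuple $\mathbf x_s$ that shares its
$P$-coordinates with $\mathbf y$ and is otherwise fresh. Attach a copy of $\sG$
\begin{itemize}
\item in both directions between $\mathbf x_s$ and $\mathbf x_t$, for each edge
$st$,
\item from $\mathbf y$ to $\mathbf x_s$, for each source $s$, and
\item from $\mathbf x_t$ to $\mathbf y'$, for each target $t$.
\end{itemize}
The result consists of a fixed global part and fixed gadgets for vertices and
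edges, so this is a first-order reduction. A path from a source to a target
forces $(a,b)\in e$. If there is no such path, assign $a$ to the components that
contain a source and $b$ to the others. This extends to a solution, because
$(a,a),(b,b)\in e$.

Suppose now that there is no such block. Let $\sP$ be an obstruction of treewidth
less than $k$ for some instance, with as few tuples as possible. We bound the
number of its tuples. Take a rooted binary tree decomposition of $\sP$ and assign
each tuple to one node. After adding isolated elements, we may enumerate all bags
as injective $k$-tuples in which each element keeps its position.

Each node carries a bounded number of tuples. Walk down from the root, always to
the child whose subtree carries more tuples. If $\sP$ has many tuples, this
branch, together with the subtrees hanging from it, splits into many consecutive
blocks that each carry a tuple. By Ramsey's theorem we can merge them so as to
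get five consecutive blocks of one idempotent type $(P,e)$, with boundary tuples
$\mathbf x_0,\ldots,\mathbf x_5$.

Delete the tuples of the third block. By minimality, the remaining structure has
a homomorphism $g$ to $\sA$. Both $g(\mathbf x_1)$ and $g(\mathbf x_4)$ lie in
$M(e)$, and they agree on $P$. By our assumption
$(g(\mathbf x_1),g(\mathbf x_4))\in e$. So $g$ can be redefined inside the three
middle blocks to give a homomorphism from $\sP$, a contradiction. Thus finitely
many obstructions suffice, and $\csp(\sA)$ is first-order definable.
\end{proof}

\section{From paths to logarithmic space}\label{sect:paths}

\begin{proposition}\label{prop:log}
If $\sA$ is reversible and has bounded pathwidth duality, then $\csp(\sA)$ is in
L.
\end{proposition}

\begin{proof}
Let $k$ bound the size of the bags, and consider the finite semigroup of
definable binary relations on $A^k$. Let $\sI$ be an instance. For $k$-tuples
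$\mathbf u,\mathbf v$ of its elements, let $E(\mathbf u,\mathbf v)$ consist of
the pairs $(g(\mathbf u),g(\mathbf v))$, where $g$ is a homomorphism to $\sA$
from the substructure induced on the entries of $\mathbf u$ and $\mathbf v$. If
$\sI$ is unsatisfiable, then the images of the bags of an obstruction form a
sequence with
\begin{equation}\label{eq:walk}
E(\mathbf u_0,\mathbf u_1)\circ\cdots\circ E(\mathbf u_{n-1},\mathbf u_n)
=\emptyset .
\end{equation}

We compute sets $F_0\subseteq\cdots\subseteq F_H$ of triples, with $H$ from
Fact~\ref{fact:simon}. The set $F_0$ consists of all triples
$(\mathbf u,E(\mathbf u,\mathbf v),\mathbf v)$. We obtain $F_{j+1}$ from $F_j$ by
two rules.
\begin{enumerate}
\item If $(\mathbf u,s,\mathbf v)$ and $(\mathbf v,s',\mathbf w)$ are in $F_j$,
add $(\mathbf u,s\circ s',\mathbf w)$.
\item For an idempotent $e$, view the triples of $F_j$ with middle entry $e$ as
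the arcs of a digraph. Call a vertex \emph{inner} if it has an incoming and an
outgoing arc. Add $(\mathbf u,e,\mathbf v)$ if there are arcs
$\mathbf u\to\mathbf u'$ and $\mathbf v'\to\mathbf v$ such that $\mathbf u'$ and
$\mathbf v'$ are joined by an undirected path of inner vertices, possibly of
length $0$.
\end{enumerate}
We reject if $F_H$ contains a triple with middle entry $\emptyset$.

Every homomorphism $g\colon\sI\to\sA$ satisfies
$(g(\mathbf u),g(\mathbf v))\in s$ for every derived triple
$(\mathbf u,s,\mathbf v)$. This is clear for the first rule. For the second, $g$
sends inner vertices to $M(e)$, where $e$ is an equivalence relation. Hence
satisfiable instances are accepted.

By induction on $j$, if the word of labels along a sequence of tuples is built in
$j$ rounds, then $F_j$ contains its product between the two ends of the sequence.
So~\eqref{eq:walk} leads to rejection. Each of the $H$ stages runs in logarithmic
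space by~\cite{Rei}, and $H$ is a constant.
\end{proof}

\section{Reversible cores of bounded width}\label{sect:algebra}

In this section and the next, $\sA$ is reversible and has bounded width. For
definable subsets of a sort, we write $C\prec J$ if $C\subsetneq J$ and no
definable set lies strictly between them. An \emph{atom on $U$} is a relation
$I\subseteq U^2$ with $0_U\prec I$.

\begin{lemma}\label{lem:prime}
Let $C\prec J$, and let $G\subseteq J^2$ be definable. Suppose that
$(c,c)\in G$ for all $c\in C$, that $C+G\subseteq C$, and that some pair of $G$
starts outside $C$ and ends in $C$. Then $\ran(G)\subseteq C$.
\end{lemma}

\begin{proof}
The set of points with a $G$-successor in $C$ is definable and properly contains
$C$, so it is $J$. If $\ran(G)\not\subseteq C$, then likewise $\ran(G)=J$. An
idempotent power $e$ of $G$ then has $M(e)=J$, and every point of $J$ has an
$e$-successor in $C$. Since $e$ is symmetric, $J\subseteq C+e\subseteq C$, a
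contradiction.
\end{proof}

\begin{lemma}\label{lem:sym}
Every atom $I$ on a sort is symmetric.
\end{lemma}

\begin{proof}
Consider the sort of triples $(a,b,x)$ with $(a,b),(a,x),(x,b)\in I$. Draw an
edge from $(a,b,x)$ to $(a,b,x')$ if $(x,x')\in I$. This relation is definable
and reflexive. Fix a non-trivial $(a,b)\in I$. The edge from $(a,b,a)$ to
$(a,b,b)$ lies on a cycle, so some edge leads from $(a,b,b)$ to a triple
$(a,b,x)$ with $x\neq b$. Then $(b,x)\in I\cap I^{-1}$, and hence
$I\cap I^{-1}=I$.
\end{proof}

The next lemma is the only place where the proofs of this section use bounded
width directly. One may think of $\Delta$ as saying that two pairs have the same
difference.

\begin{lemma}\label{lem:abelian}
Let $I$ be an atom on $U$. Let $\Delta$ be a definable, reflexive and symmetric
relation on $I$ that relates trivial pairs only to trivial pairs. Then there is
no non-trivial $(a,b)\in I$ with $(a,a)\mathrel\Delta(b,b)$.
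\end{lemma}

\begin{proof}
Suppose that $(a,b)$ is such a pair. Let $\Gamma$ be a finite graph with a
distinguished vertex $o$ and an ordering of the edges at each vertex. We define a
system of constraints over $U$. A vertex $v$ of degree $d$ has variables
$p^v_0,\ldots,p^v_d$, and the \emph{step} of its $i$-th edge is
$(p^v_{i-1},p^v_i)$. The \emph{end pair} of $v$ is $(p^v_0,p^v_d)$. The
constraints are as follows.
\begin{itemize}
\item For each edge, the step at one end is $\Delta$-related to the reverse of
the step at the other end. The choice of the first end is arbitrary.
\item The end pair of every $v\ne o$ is trivial, and the end pair of $o$ is in
$I$.
\end{itemize}
For values in $\{a,b\}$, an edge constraint holds if both steps are trivial, or
if one is $(a,b)$ and the other is $(b,a)$. Here we use Lemma~\ref{lem:sym}.

\emph{The end pair of $o$ is trivial in every solution.} We prove this by
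induction on the number of edges. It is clear if there are none. If a step of an
edge is trivial in a solution, then so is its other step. Deleting that edge
gives a solution for a smaller graph, and the induction hypothesis applies. This
always happens if some $v\neq o$ has degree $1$.

Otherwise $\Gamma$ has a cycle. Choose an edge on it, and let $G\subseteq I^2$
consist of the pairs formed by a fixed step of this edge and the end pair of $o$,
taken over all solutions. Constant assignments show that $G$ contains the
identity on $0_U$. By induction, $0_U+G\subseteq 0_U$. Now orient the cycle. At
each of its vertices give the outgoing edge the step $(a,b)$ and the incoming
edge the step $(b,a)$, and make all other steps trivial, with values in
$\{a,b\}$. This is a solution in which the chosen step is non-trivial and the end
pair of $o$ is trivial. Lemma~\ref{lem:prime} yields $\ran(G)\subseteq 0_U$, as
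required.

Let $\Gamma$ be the complete bipartite graph with $n+1$ rows and $n$ columns,
together with a vertex $o$ adjacent to all of them. At $o$, the edges to rows and
to columns alternate. Add the constraint that the end pair of $o$ lies in the
orbit of $(a,b)$. By the previous paragraphs the system is unsatisfiable.

We show that it is $n$-consistent. Always give the variables of $o$ the values
$a,b,a,\ldots,b$. So its steps towards rows are $(a,b)$ and its steps towards
columns are $(b,a)$. Consider a partial matching between rows and columns. Give a
matched row the step $(a,b)$ towards its partner and $(b,a)$ towards $o$. Give a
matched column the opposite steps. Make all their other steps trivial. This
satisfies all constraints among $o$ and the matched vertices, and the values at a
vertex depend only on its partner. Fewer than $n$ variables involve fewer than
$n$ edges of the matching, and such a matching extends to any further vertex. For
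large $n$ this contradicts Fact~\ref{fact:width}.
\end{proof}

An atom on $U$ is \emph{monolithic} if it is contained in every definable
equivalence relation on $U$ other than $0_U$. We now recover the two coordinates
of Example~\ref{ex:pairs}.

\begin{lemma}\label{lem:units}
Let $Q$ be a sort, let $C\prec Q$, and let $R\subseteq Q^3$ be definable. Suppose
that for all $x,z\in Q$,
\[
\exists c\in C\ R(x,c,z)\quad\Longleftrightarrow\quad x=z
\quad\Longleftrightarrow\quad \exists c\in C\ R(c,x,z).
\]
Then there are a sort $U$ and definable maps $\lambda,\rho\colon Q\to U$ such
that
\begin{enumerate}
\item $\lambda(q)=\rho(q)$ if and only if $q\in C$, and $\lambda(C)=U$;
\item $I=\{(\lambda(q),\rho(q))\mid q\in Q\}$ is a monolithic atom on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $c\in C$ a \emph{left unit} of $q$ if $R(c,q,q)$, and a \emph{right unit} of
$q$ if $R(q,c,q)$. Every $q$ has units of both kinds, and the only unit of
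$c\in C$ is $c$.

\emph{No $q\notin C$ has a left unit that is also a right unit.} Suppose that $c$
is such a unit. Lemma~\ref{lem:prime}, applied to $\{(x,y)\mid R(x,y,x)\}$, shows
that $R(x,y,x)$ implies $y\in C$. So for $(x,y,z)\in R$ we have $x=z$ if and only
if $y\in C$. Consider the pairs $(x,z)$ such that $R(x,y,z)$ holds for some $y$
and such that $x$ and $z$ have a common right unit. They form a definable
reflexive relation on $Q$ containing $(c,q)$. Choose an atom inside it. Relate
two pairs $(x,z)$ and $(x',z')$ of this atom if $R(x,y,z)$ and $R(x',y,z')$ hold
for a common $y$. This relation contradicts Lemma~\ref{lem:abelian}, because a
common right unit of $a$ and $b$ relates $(a,a)$ to $(b,b)$.

A \emph{chain} is a sequence $c_0,\ldots,c_m$ in $C$ in which any two consecutive
members are both left units, or both right units, of some element of $Q$. Let
$\psi$ be the definable equivalence relation of being joined by a chain.

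\emph{No $q\notin C$ has a left unit that is $\psi$-equivalent to a right unit.}
Otherwise choose such a $q$ and a chain $c_0,\ldots,c_m$ from a left unit of $q$
to a right unit of $q$, with $m$ least possible. Then $m\geq1$ and $c_0\neq c_1$,
so the first link of the chain is witnessed by some $q_1\notin C$. Let $G(y,z)$
say that there is a chain of length $m$ from a left unit of $z$ to a right unit
of $z$, whose links are of the same kinds (left or right) as in the chosen chain,
and whose first link is witnessed by $y$. Then $G$ contains the identity on $C$.
If $y\in C$, the first link is trivial, so $z\in C$ by the choice of $m$. The
constant chain at $c_0$ gives $G(q_1,c_0)$. But $G(q_1,q)$ also holds, contrary
to Lemma~\ref{lem:prime}.

Let $\theta\supseteq\psi$ be maximal among the definable equivalence relations on
$C$ that separate the left units from the right units of some element of $Q$. Put
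$U=C/\theta$, and let $\lambda(q)$ and $\rho(q)$ be the classes of the left and
of the right units of $q$. The set $\{q\mid\lambda(q)=\rho(q)\}$ is definable,
contains $C$ and is not $Q$, so it is $C$. This proves the first item. Taking
preimages under $(\lambda,\rho)$ and using $C\prec Q$ shows that $I$ is an atom.
It is monolithic by the maximality of $\theta$.
\end{proof}

Fix a monolithic atom $I$ on a sort $U$. An \emph{implication} is a definable
relation $S\subseteq I\times U^2$ that contains all constant tuples, and in which
every tuple $(a,b,u,v)$ with $a=b$ has $u=v$. It is \emph{proper} if it has a
tuple with $u\neq v$.

\begin{lemma}\label{lem:converse}
In a proper implication $S$, every tuple with $u=v$ has $a=b$. Moreover, the
projection $N$ of $S$ to its last two coordinates contains $I$.
\end{lemma}

\begin{proof}
The relation $N$ is reflexive and different from $0_U$. The alternating products
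of $N$ and $N^{-1}$ increase to a definable equivalence relation, which contains
$I$. Let $m$ be least such that one of the two alternating products of length $m$
contains $I$. As $I$ is symmetric, we may swap $u$ and $v$ and assume that this
product is $N\circ W$. Here $W=N^{-1}\circ N\circ\cdots$ has length $m-1$, and
$W=0_U$ if $m=1$. Since $I$ is an atom and $I\not\subseteq W$, we have
$W\cap I=0_U$.

Let $G\subseteq I^2$ relate $(a,b)$ to $(u,w)$ if $S(a,b,u,v)$ and $W(v,w)$ hold
for some $v$. Then $G$ contains the identity on $0_U$, we have
$0_U+G\subseteq W\cap I=0_U$, and $\ran(G)=I$. By Lemma~\ref{lem:prime}, $G$
relates no non-trivial pair to a trivial one. In particular, $S$ has no tuple
with $a\ne b$ and $u=v$. If $m\geq2$, then $N^{-1}\subseteq W$, and a tuple of
$S$ with $u\neq v$ would relate the non-trivial pair $(a,b)$ to $(u,u)$. Hence
$m=1$ and $I\subseteq N$.
\end{proof}

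\begin{lemma}\label{lem:projection}
Let $S$ be a proper implication. Then either $(u,v)=(a,b)$ in all tuples of $S$,
or $(u,v)=(b,a)$ in all tuples of $S$.
\end{lemma}

\begin{proof}
\emph{No proper implication contains a tuple $(c,c,d,d)$ with $c\neq d$.} Suppose
that $S$ does, and view $S'=S\cap(I\times I)$ as a binary relation on $I$. By
Lemma~\ref{lem:converse}, its range is $I$, and it relates trivial pairs only to
trivial pairs, in both directions. Its domain properly contains $0_U$, so it is
$I$. A large power $\Delta$ of $S'\circ S'^{-1}$ is therefore an equivalence
relation on $I$ that relates trivial pairs only to trivial pairs. The relation
$\{(x,y)\mid (x,x)\mathrel\Delta(y,y)\}$ is a definable equivalence relation on
$U$ containing $(c,d)$. So it contains $I$, contrary to
Lemma~\ref{lem:abelian}.

Thus every tuple of $S$ with $a=b$ is constant. We claim that $u=a$ throughout
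$S$ or $u=b$ throughout $S$. Otherwise the tuples $(a,b,a,u)$ form a proper
implication, and so do the tuples $(a,b,b,u)$. Put
\[
W=\{(a,b,u)\mid (a,u)\in I\text{ and }S(a,b,u,v)\text{ for some }v\}.
\]
By Lemma~\ref{lem:converse}, a tuple of $W$ with two equal entries is constant,
and the projection of $W$ to its first and third coordinates is $I$.

The tuples $(a,u,b,b')$ with $W(a,b,u)$ and $W(a,b',u)$ form an implication. It
has a tuple with $a\neq u$ and $b=b'$, so it is not proper. In other words, the
first and third entries of a tuple of $W$ determine the second. It follows that
\[
S^*=\{(a,b,a',b')\mid (a,b)\in I\text{ and }
\exists u\,(W(a,b',u)\wedge W(b,a',u))\}
\]
is an implication. Any non-constant tuple $(a,b,u)\in W$ gives
$(a,a,b,b)\in S^*$ with $a\ne b$. Moreover, $S^*$ is proper. Indeed, take a
non-trivial $(a,b)\in I$. As $(b,a)\in I$, there is $a'$ with $W(b,a',a)$, and
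necessarily $a'\neq a$. Together with $W(a,a,a)$ this gives $(a,b,a',a)\in S^*$.
This contradicts the first paragraph and proves the claim.

The same claim holds for $v$. Since $S$ is proper, $u$ and $v$ do not copy the
same coordinate.
\end{proof}

\section{From trees to paths}\label{sect:trees}

Fix $k$. A \emph{tree formula} $T$ is a finite rooted tree in which every node
has at most two children. Each node $v$ is a variable ranging over $A^k$, and it
carries one constraint $R_v$, a definable relation on $v$ and its children. We
say that $u$ is \emph{below} $v$ if it is a proper descendant of $v$. We use the
following notation.
\begin{itemize}
\item $T_v$ is the subtree rooted at $v$, and $C_v$ is the set of values of $v$
in the solutions of $T_v$.
\item $D_v$ is the projection of $R_v$ to $v$. Thus $C_v\subseteq D_v$.
\item For $u$ below $v$, $E_{uv}$ is the relation between $u$ and $v$ defined by
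the constraints carried by the nodes of $T_v$ outside $T_u$. Thus
$C_v=C_u+E_{uv}$, and $E_{uw}=E_{uv}\circ E_{vw}$ if $v$ is below $w$.
\end{itemize}
The \emph{gap} of $T$ is the greatest length, over all nodes $v$, of a strictly
increasing chain of definable sets from $C_v$ to $D_v$. It is bounded in terms of
$\sA$ and $k$.

An \emph{unfolding of $T$ at $v$} is a conjunction of constraints with a
distinguished variable $y$, together with a map from its variables to $T_v$ that
sends $y$ to $v$ and constraints to constraints of $T$. It \emph{defines} the set
of values of $y$ in its solutions, which is a superset of $C_v$. It has
\emph{width} at most $p$ if it has a path decomposition whose bags have at most
$p$ variables and all contain $y$.

Gluing two unfoldings of width at most $p$ at $y$ preserves the bound $p$. So for
$p\geq 3$ there is a least set $D^p_v$ defined at $v$ by an unfolding of width at
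most $p$, and $C_v\subseteq D_v^p\subseteq D_v$. Attaching fresh unfoldings of
width at most $p'$ to variables of a formula of width at most $p$ gives width at
most $p+p'$.

\begin{proposition}\label{prop:trees}
For every $k$ there is $p$ such that $D_v^p=C_v$ for every tree formula and every
node $v$.
\end{proposition}

\begin{proof}
We use induction on the gap $h$. For $h=0$ we take $p=3$. Let $h\geq1$, and let
$f$ be a bound for gap at most $h-1$. From now on, tree formulae have gap at most
$h$.

\paragraph{Step 1: stubborn nodes.}
Call $v$ \emph{$p$-stubborn} if $D_v^p=D_v\neq C_v$. We need two observations.
\begin{enumerate}
\item[(S1)] If $T_v$ has no $p$-stubborn node, then $D_v^{p+f}=C_v$.
\item[(S2)] Below every $(p+f+4)$-stubborn node there are two incomparable
$p$-stubborn nodes.
\end{enumerate}
For (S1), conjoin $D_u^p(u)$ to $R_u$ at every node $u$ of $T_v$. The sets $C_u$
do not change, and the gap becomes at most $h-1$. Apply the induction hypothesis
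and replace each $D_u^p$ by an unfolding that defines it. For (S2), suppose that
all $p$-stubborn nodes of $T_v$ lie on one branch. The constraints of that branch
have width at most $4$, and (S1) applies to each subtree hanging from it. Hence
$D_v^{p+f+4}=C_v$.

By (S1), it suffices to find $p$ for which no tree formula has a $p$-stubborn
node. Suppose, for a contradiction, that for every $n\geq3$ there is a tree
formula $T^n$ whose root $r$ is $n$-stubborn.

In each $T^n$ fix $t\in D_r\setminus C_r$. To \emph{prune} at $v$ is to replace
the subtree of each child of $v$ by a leaf carrying the full relation. This turns
$C_v$ into $D_v$, does not increase the gap, and can only enlarge $D_r^n$. Prune
at nodes with $C_v\neq D_v$ as long as $t$ stays outside $C_r$. The root remains
$n$-stubborn, and we obtain
\begin{equation}\label{eq:essential}
t\in\ran(E_{vr})\quad\text{for every $v\neq r$ with $C_v\neq D_v$.}
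\end{equation}

\paragraph{Step 2: a dense idempotent.}
We claim that there are a number $p$, an idempotent relation $e$, a formula
$T=T^n$, and nodes $z$ and $w$ of $T$ with $w$ below $z$, with the three
properties that follow. Call a node $x$ \emph{good} if it is below $w$,
$E_{xz}=e$, and $E_{x'x}=e$ for some $x'$ below $x$.
\begin{enumerate}
\item[(a)] Every $p$-stubborn node of $T_w$ has a good node below it.
\item[(b)] The node $w$ is $(p+2f+7)$-stubborn.
\item[(c)] For some good $x$, the node $x'$ can be chosen $p$-stubborn.
\end{enumerate}

View each $T^n$ as a finite tree with a unary predicate ``$p$-stubborn'' for each
$p$, and a binary predicate ``$E_{uv}=s$'' for each of the finitely many
definable binary relations $s$ on $A^k$. Take a non-principal ultraproduct of
these trees. It is $\aleph_1$-saturated. Call one of its nodes \emph{large} if it
is $p$-stubborn for all $p$. The root is large. By (S2) and saturation, every
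large node has a large node below it.

For large nodes $z,w$ with $w$ below $z$, let $\Theta(z,w)$ be the set of pairs
$(E_{xz},E_{x'x})$, where $x$ is a large node below $w$ and $x'$ is a large node
below $x$. This finite set can only shrink as $w$ descends. So for each large $z$
there is a large $w(z)$ below $z$ such that $\Theta(z,w')=\Theta(z,w(z))$ for all
large $w'$ below $w(z)$.

Choose large nodes $z_1,z_2,\ldots$ with $z_{i+1}$ below $w(z_i)$. By Ramsey's
theorem there are $i<j<l$ such that $E_{z_jz_i}$, $E_{z_lz_j}$ and $E_{z_lz_i}$
are the same relation $e$. Then $e$ is idempotent. Put $z=z_i$ and $w=w(z_i)$. We
have $(e,e)\in\Theta(z,w)$, so every large node of the subtree at $w$ has a good
node below it. By saturation, (a) holds for some $p$. Property (b) holds because
$w$ is large, and (c) is witnessed by $z_j$ and $z_l$. For fixed $p$ and $e$ these
properties are first-order, so they hold in some $T^n$. This proves the claim.

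\paragraph{Step 3: coordinates.}
Put $C=C_z$ and $M=M(e)$. For good $x$ we have $C_x=C_{x'}+e$, and therefore
$C=C_x+e=C_x$. Consequently
\[
C+e=C=(C\cap M)+e .
\]
Take $x,x'$ as in (c). By~\eqref{eq:essential}, some values of $x'$, $x$ and $z$
lead to the value $t$ at the root. The value of $x$ lies in $M$. It does not lie
in $C_x$, because $t\notin C_r$. Hence $M\not\subseteq C$.

By reversibility, $e$ is an equivalence relation on $M$, and $C\cap M$ is a union
of its classes. Let $J$ be a minimal definable union of classes with
$C\cap M\subsetneq J\subseteq M$. Put $Q=J/e$ and $\bar C=(C\cap M)/e$, so that
$\bar C\prec Q$. Fix $q\in J\setminus C$.

Below each lowest $p$-stubborn node of $T_w$ choose one good node, using (a). Let
$X$ be the set of chosen nodes. They are pairwise incomparable, and
$|X|\geq2$ by (b) and (S2). For $x\in X$ the subtree $T_x$ has no $p$-stubborn
node. Every $p$-stubborn node of $T_w$ has a member of $X$ below it.

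Take distinct $x,y\in X$. Let $\Omega(x,y,z)$ be defined by the constraints of
$T_z$ outside $T_x$ and $T_y$. Define a ternary relation on $J$ by
\[
R(\hat x,\hat y,z)\quad\Longleftrightarrow\quad
\exists x,y\ \bigl(e(\hat x,x)\wedge e(\hat y,y)\wedge\Omega(x,y,z)\bigr).
\]
As $\hat y$ ranges over $C\cap M$, the variable $y$ ranges over $C=C_y$. So
$R(\hat x,\hat y,z)$ holds for some $\hat y\in C\cap M$ if and only if
$(\hat x,z)\in e\circ E_{xz}=e$. The same is true with $x$ and $y$ exchanged.
Thus Lemma~\ref{lem:units} applies to $Q$, $\bar C$ and the image of $R$ in
$Q^3$. It gives a sort $U$, a monolithic atom $I$, and maps $\lambda,\rho$, which
we regard as maps on $J$.

\paragraph{Step 4: a formula of smaller gap.}
Form a tree formula $T'$ with root $w$ as follows.
\begin{itemize}
\item Keep the nodes of $T_w$ that have a member of $X$ below them, with their
constraints.
\item Make each $x\in X$ a leaf carrying the set $J+e$, which contains $C$ and
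$q$.
\item Make every other child $v$ of a kept node a leaf carrying $C_v$.
\end{itemize}
Write $C'_v$ for the sets defined by the subtrees of $T'$. Then
$C_v\subseteq C'_v$ for all nodes $v$ of $T'$.

Let $v$ be a kept node, and let $x\in X$ be below it. Since
$(q,q)\in e=E_{xv}\circ E_{vz}$, there is $b_v$ with $(q,b_v)\in E_{xv}$ and
$(b_v,q)\in E_{vz}$. Then $b_v\in C'_v$. On the other hand $b_v\notin C_v$,
because $q\notin C$. So $C_v\subsetneq C'_v\subseteq D_v$ at every kept node, and
$T'$ has gap at most $h-1$.

For each leaf $v$ of $T'$, the subtree $T_v$ has no $p$-stubborn node. By (S1),
the constraint at that leaf is implied by an unfolding of $T$ of width at most
$p+f$. Applying the induction hypothesis to $T'$, we conclude that
\begin{equation}\label{eq:known}
D_v^{p+2f}\subseteq C'_v\quad\text{for every node $v$ of $T'$.}
\end{equation}

\paragraph{Step 5: links.}
Let $\Psi$ be the conjunction of $T'$ with
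\[
E_{wz}(w,z)\wedge J(z)\wedge\bigwedge_{x\in X}
\bigl(J(\hat x)\wedge e(\hat x,x)\bigr),
\]
where the $\hat x$ are new variables. The \emph{coordinates} are the terms
$\lambda(z)$, $\rho(z)$, and $\lambda(\hat x)$, $\rho(\hat x)$ for $x\in X$. Two
coordinates are \emph{linked} if they are equal in all solutions of $\Psi$. The
\emph{leaf equations} are $\lambda(\hat x)=\rho(\hat x)$ for $x\in X$.

Every element of $U$ is the common value of all coordinates in some solution of
$\Psi$. Indeed, let $c\in C\cap M$, and take a solution of $T_z$ with $z=c$. For
$x\in X$ the value of $x$ is in $C$, so we may choose $\hat x\in C\cap M$ with
$e(\hat x,x)$. Also $(x,c)\in E_{xz}=e$. Hence $\hat x$ and $c$ are in the same
class, and all coordinates equal $\lambda(c)$.

We claim the following. If $\Psi$ together with a set $\Sigma$ of leaf equations
implies $u=v$ for two coordinates $u,v$, then $u$ and $v$ are joined by a path of
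links and equations from $\Sigma$. This is clear for $\Sigma=\emptyset$.
Otherwise remove one equation $a=b$ from $\Sigma$, leaving $\Sigma'$. The values
of $(a,b,u,v)$ in the solutions of $\Psi\wedge\Sigma'$ form an implication, by
the previous paragraph. By Lemma~\ref{lem:projection}, $\Psi\wedge\Sigma'$
implies $u=v$, or implies $(u,v)=(a,b)$, or implies $(u,v)=(b,a)$. The claim
follows by induction on $|\Sigma|$.

All the leaf equations together force $\hat x\in C$, and hence $x\in C_x$, for
every $x\in X$. So they force $z\in C$, that is, $\lambda(z)=\rho(z)$. The
coordinates $\lambda(z)$ and $\rho(z)$ are not linked, because $\Psi$ has a
solution with $z=q$. By the claim there are distinct $x_1,\ldots,x_m\in X$, with
$m\geq1$, such that
\begin{itemize}
\item $\lambda(z)$ is linked to a coordinate of $\hat x_1$,
\item a coordinate of $\hat x_i$ is linked to a coordinate of $\hat x_{i+1}$ for
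$1\le i<m$, and
\item a coordinate of $\hat x_m$ is linked to $\rho(z)$.
\end{itemize}

\paragraph{Step 6: the tour.}
For each of these $m+1$ links, take a copy of the constraints on the paths from
$w$ down to the one or two leaves involved. At every child $v$ that hangs off
these paths, attach an unfolding of $T$ defining $D_v^{p+2f}$. Glue all the
copies at $w$, and glue consecutive copies at their common leaf $x_i$. At each
$x_i$ attach an unfolding defining $C$, using (S1). The result $\varphi$ is an
unfolding of $T$ at $w$.

Without the attachments, $\varphi$ has width at most $7$. We traverse the copies
in order, and a bag holds $w$, the two current leaves, the start of the second
branch, and the variables of one constraint. So $\varphi$ has width at most
$p+2f+7$.

The value $b_w\in D_w$ from Step~4 satisfies $(b_w,q)\in E_{wz}$. By (b), the
formula $\varphi$ has a solution with $w=b_w$. Put $z=q$. For each $i$, the value
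of $x_i$ lies in $C$, so we may choose $\hat x_i\in C\cap M$ with
$e(\hat x_i,x_i)$. By~\eqref{eq:known}, the values on each copy, together with
these values of $z$ and of the $\hat x_i$ involved, extend to a solution of
$\Psi$. Hence they satisfy the link for which that copy was made. Also
$\lambda(\hat x_i)=\rho(\hat x_i)$ for each $i$. Following the links, we get
$\lambda(q)=\rho(q)$. This contradicts $q\notin C$.
\end{proof}

\begin{corollary}\label{cor:path}
Every reversible core of bounded width has bounded pathwidth duality.
\end{corollary}

\begin{proof}
Let $\sP$ be an obstruction with a rooted binary tree decomposition whose bags
are enumerated as $k$-tuples, with repetitions allowed. Let $R_v$ state the
atomic formulae of $\sP$ within the bag $v$. Let it also state the equalities
between those coordinates of $v$ and its children that name the same element of
$\sP$. This is a tree formula with $C_r=\emptyset$ at the root.

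By Proposition~\ref{prop:trees}, it has an unsatisfiable unfolding of width at
most $p$. Expand each variable into its $k$ coordinates, and identify the
coordinates joined by equalities. The two sides of each equality share a bag, so
we retain a path decomposition with bags of size at most $kp$. The resulting
structure is unsatisfiable and maps homomorphically to $\sP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $\sA$ by its model-complete core. If the core is not reversible, then
$\csp(\sA)$ is NL-hard by Proposition~\ref{prop:nl}. If it is reversible, then
$\csp(\sA)$ is in L by Corollary~\ref{cor:path} and Proposition~\ref{prop:log}.
In that case it is first-order definable or L-hard by Proposition~\ref{prop:fo}.
\end{proof}

\section{Summary and Future Work}\label{sect:future}

We have determined the boundary of logarithmic space among the
$\omega$-categorical CSPs of bounded width. Unless L${}={}$NL, such a CSP is in L
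exactly when the model-complete core of its template is reversible. In
particular, any counterexample to the research question of~\cite{DW}, which asks
whether such problems within the Bodirsky--Pinsker conjecture are always in NL or
P-complete, has to be NL-hard.

Two problems remain. The first is the boundary of NL. Steps 1 and 2 in the proof
of Proposition~\ref{prop:trees} do not use reversibility, so the missing part is
a version of Section~\ref{sect:algebra} in which links are inequalities. The
second is to extend Corollary~\ref{cor:finite} to all first-order reducts of
finitely bounded homogeneous structures. By Theorem~\ref{thm:main}, it would
suffice to show that in this class a reversible core without bounded width has a
Mod$_p$L-hard CSP for some prime $p$.

\end{document}
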